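\documentclass[10pt]{article}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}

\begin{document}
\title{Global Solvability of the Stokes Immersed Boundary Problem\\ at Infinite Viscosity Contrast}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a closed Hookean string that encloses a planar Stokes fluid and is surrounded by a medium of zero viscosity. This is an endpoint of the Peskin problem with viscosity contrast, and we analyze it for data of arbitrary size. The problem is exactly solvable: one conformal welding of the initial data and one convex minimization give the string at any time of its lifespan. As a consequence, a smooth string either converges exponentially to a circle, with universal constants, or forms a cusp or a self-contact before a universal time while its spatial derivatives stay bounded. Both singularities occur. We then prove that every simple closed string of finite energy launches a global weak solution, in which the fluid may overlap itself as a branched sheet. Weak solutions satisfy the energy inequality and carry no defect measure. They agree with the smooth solution while it exists, and are analytic at every positive time at which the string is a simple curve.
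\end{abstract}

\section{Introduction}

Peskin's immersed boundary formulation \cite{Pes} describes an elastic structure that is carried by a viscous fluid and acts on it through a singular force. Its simplest instance, a closed Hookean string in a planar Stokes flow, is now called the Peskin problem. Lin and Tong \cite{LT}, and independently Mori, Rodenberg and Spirn \cite{MRS}, proved local well-posedness and the stability of evenly stretched circles. Their results have been extended to critical spaces and general tension laws \cite{CS,CHN,CN,GH}, to different viscosities inside and outside the string \cite{GMS}, to the Navier--Stokes equations \cite{TW2}, and to three dimensions \cite{GHKMZ}.

The basic question left by these works is what happens far from equilibrium. The global theorems in this literature all restrict the shape of the string. Tong \cite{Tong} treated a straight string with stretching in the energy class. Tong and Wei \cite{TW} allowed large stretching when the shape satisfies an angle condition that measures its distance from a circle. For general shapes there are continuation criteria, which assume a bound on a subcritical norm \cite{MRS,GMS}. The energy is supercritical and gives no such bound. Nor does it directly yield weak solutions, because the elastic stress is quadratic in the tangent vector and need not pass to weak limits.

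In this paper we answer the question at one end of the range of viscosity contrasts of \cite{GMS}, where the exterior viscosity is zero. We find a formula for the solution, classify its singularities and its long-time behavior, and construct global weak solutions in the energy class. We do not settle the large-data problem for equal viscosities; Section \ref{sec:conclusion} explains where the method stops.

We build on the complex-variable theory of viscous drops with surface tension, begun by Hopper \cite{Hop} and Richardson \cite{Ric}. The evolution law for moments and the link with quadrature domains are known there \cite{CHK,CT}, and Siegel \cite{Sie} used these methods with variable tension. In that theory the moments are transported by a holomorphic vector field that is coupled to the unknown shape. Our starting point is that for a Hookean string this field can be computed in advance. The minimization problem that we then use is of the type studied in \cite{ABKS}.

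\subsection{The immersed boundary problem at infinite viscosity contrast}

We identify $\R^2$ with $\C$. Let $X(s,t)$, $s\in\T=\R/2\pi\mathbb{Z}$, be the string, oriented counterclockwise. Let $\Omega_t$ be the region it encloses and $n$ the outer normal. We set the interior viscosity $\mu_0$ and the elastic constant $k_0$ equal to $1$, so that time is measured in units of $\mu_0/k_0$. The problem is
\begin{equation}\label{eq:model}
\begin{aligned}
&-\Delta u+\nabla p=0,\quad \operatorname{div}u=0&&\text{in }\Omega_t,\\
&|X_s|\,(\nabla u+\nabla u^T-p\,\mathrm{Id})\,n=X_{ss},\quad X_t=u(X,t)&&\text{on }\partial\Omega_t,
\end{aligned}
\end{equation}
with $X(\cdot,0)=X_0$. It is invariant under rigid motions $X\mapsto e^{i\alpha(t)}X+a(t)$, and uniqueness is always understood modulo these. The energy is $E=\frac12\int_\T|X_s|^2ds$. We write the area of $\Omega_0$ as $\pi R^2$.

A smooth string is \emph{well-stretched} if it is injective and $X_s\neq0$. A \emph{classical solution} is smooth on $\T\times[0,T)$ and well-stretched at each time.

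Throughout, $\D$ is the unit disc, $\D_r=r\D$, $dA$ is area measure, and $\cH^p$ is the Hardy space of $\D$. Recall that $\cH^2$ embeds compactly in $L^2(\D)$. The symbol $\oint$ denotes the integral over $\zeta=e^{i\theta}$ with respect to $d\theta$. For standard facts on conformal maps we refer to \cite{Pom}.

\subsection{Conformal formulation}

Let $X_0\in H^1(\T)$ be injective. Fix a conformal map $z_0:\D\to\Omega_0$ and write $X_0(s)=z_0(e^{i\theta_0(s)})$. The function $\theta_0$ is strictly increasing, and it is absolutely continuous by the theorem of F. and M. Riesz.

\begin{definition}\label{def:chain}
Let $\gamma$ map $\{|\xi|>1\}$ conformally into $\C\setminus\{0\}$, with $\gamma(\infty)=\infty$. For $t>0$ let $\Sigma_t$ be the interior of the curve $s\mapsto\gamma(e^{is+t/2})$. Let $\varphi_t:\D\to\Sigma_t$ be conformal with $\varphi_t(0)=0<\varphi_t'(0)$, and define a continuous function $\theta$ by
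\begin{equation}\label{eq:weld}
\varphi_t(e^{i\theta(s,t)})=\gamma(e^{is+t/2}).
\end{equation}
We call $\gamma$ a \emph{chain for $X_0$} if, as $t\to0$, $\theta(\cdot,t)\to\theta_0$ uniformly, $\varphi_t$ converges locally uniformly to a conformal map $\varphi_0$, and $\varphi_0(e^{i\theta_0(s)})=\gamma(e^{is})$ for $d\theta_0$-almost every $s$.
\end{definition}

The last condition is conformal welding, in an almost-everywhere form similar to that of \cite{Ham}. Geometrically, $\Sigma_t$ is the surface obtained by gluing the flat cylinder $\T\times[0,t/2)$ to $\Omega_0$ along the string. Given a chain, we set
\[
m(e^{i\theta(s,t)},t)=\theta_s(s,t),\qquad V=\frac{\partial_t\varphi_t}{\varphi_t'},\qquad \omega_t=\varphi_t^{-1}\circ\varphi_0,\qquad \nu_t=(\omega_t)_\#\big(|z_0'|^2dA\big).
\]
For $t>0$, $m$ is smooth and positive, $V$ is smooth on $\overline\D$, and $\nu_t$ is a measure of mass $\pi R^2$ with compact support in $\D$. None of these objects involves the solution.

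\begin{proposition}\label{prop:form}
Let $X_0$ be smooth and well-stretched. Then it has a chain, unique up to a positive factor, and $\varphi_t,\theta,m,V$ are smooth up to $t=0$. A smooth family $X$ of well-stretched strings starting from $X_0$ solves \eqref{eq:model} if and only if
\begin{equation}\label{eq:X}
X(s,t)=z(e^{i\theta(s,t)},t),
\end{equation}
where $z(\cdot,t):\D\to\Omega_t$ is conformal and, with $f=z_\zeta$ and $\Phi=z_t-Vf$, there is a smooth function $W$ such that
\begin{equation}\label{eq:W}
\bar f\,W_\zeta=-\Re(\bar f\,\Phi_\zeta)\ \text{ in }\D,\qquad W=\tfrac12\zeta mf\ \text{ on }\partial\D.
\end{equation}
In that case $u\circ z=\Phi+W$ and $p\circ z=-2\Re(\Phi_\zeta/f)$.
\end{proposition}

In these variables the energy and the viscous dissipation are
\[
E=\frac12\oint m|f|^2,\qquad \cD=4\int_\D|W_{\bar\zeta}|^2dA .
\]
Equation \eqref{eq:W} makes sense whether or not $z$ is injective. As in the Douglas--Rad\'o approach to Plateau's problem, we therefore allow the fluid to fill a branched disc.

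\begin{definition}\label{def:weak}
A \emph{weak solution} consists of a chain for $X_0$ and a continuous function $z$ on $\D\times[0,\infty)$, holomorphic and nonconstant in $\zeta$, with $z(\cdot,0)=z_0$ and $z_t\in L^2_{loc}(\D\times(0,\infty))$, such that:
\begin{enumerate}
\item $f(\cdot,t)\in\cH^2$ for every $t>0$;
\item for almost every $t$, \eqref{eq:W} holds with some $W(\cdot,t)\in H^1(\D)+\cH^2$, measurable in $t$;
\item $E(t)+\int_0^t\cD\,d\tau\le E(0)$ for every $t>0$.
\end{enumerate}
The string is defined by \eqref{eq:X}.
\end{definition}

Lemma \ref{lem:flow} will show that such a solution satisfies each equation of \eqref{eq:model} on the sheet $z(\cdot,t)$, with the true elastic force and no defect term.

\subsection{Main results}

For zero-free holomorphic functions $f\in L^2(\D)$ and $t>0$, define
\begin{equation}\label{eq:J}
\cJ_t(f)=\int_\D|f|^2dA-2\int_\D\ln|f|\,d\nu_t .
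\end{equation}
This is a strictly convex functional of the harmonic function $\ln|f|$.

\begin{theorem}[Solution formula]\label{thm:formula}
Let $X_0$ be smooth and well-stretched. Then \eqref{eq:model} has a unique maximal classical solution, on an interval $[0,T)$. It is given by \eqref{eq:X}, where for $0<t<T$ the function $z_\zeta(\cdot,t)$ is the minimizer of $\cJ_t$. The minimizer is unique up to a constant factor of modulus one.
\end{theorem}

\begin{theorem}[Behavior of all classical solutions]\label{thm:dichotomy}
Exactly one of the following holds.
\begin{enumerate}
\item $T=\infty$, and there are $a(t)\in\C$, $\alpha(t)\in\R$ and constants $C_j$, depending only on $j$, such that
\[
\big\|X(s,t)-a(t)-Re^{i(s+\alpha(t))}\big\|_{C^j(\T)}\le C_jR\,e^{-t/2},\qquad t\ge7,\ j\geq0 .
\]
\item $T<7$. After rigid motions, $X(\cdot,t)$ converges in $C^\infty(\T)$ as $t\to T$ to a real-analytic string that has a cusp or a double point.
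\end{enumerate}
There are real-analytic data that form a cusp and no double point, and others that form a double point and no cusp.
\end{theorem}

Neither the time $7$ nor the constants $C_j$ depend on the shape, the stretching or the energy of $X_0$.

\begin{theorem}[Existence of global weak solutions]\label{thm:weak}
Every injective, counterclockwise $X_0\in H^1(\T)$ has a weak solution on $[0,\infty)$.
\end{theorem}

\begin{theorem}[Regularity, uniqueness and convergence]\label{thm:prop}
Every weak solution has the following properties.
\begin{enumerate}
\item If $X(\cdot,t)$ is injective at some time $t>0$, then it is real-analytic, and $z_\zeta(\cdot,t)$ is the minimizer of $\cJ_t$.
\item If $X_0$ is smooth and well-stretched, then $X$ agrees with the classical solution on $[0,T)$.
\item There is an integer $d$ with $1\le d\le E(0)/(\pi R^2)$ such that, after rigid motions, $X(s,t)\to d^{-1/2}Re^{ids}$ uniformly as $t\to\infty$.
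\end{enumerate}
\end{theorem}

Section \ref{sec:form} proves Proposition \ref{prop:form} and derives the conservation laws. Section \ref{sec:est} collects estimates for the chain and for a moment problem. Classical solutions are treated in Section \ref{sec:classical}, and weak solutions in Sections \ref{sec:weak} and \ref{sec:prop}. The singular solutions are constructed in Appendix \ref{app}.

\section{Problem Reformulation and the Flow Field}\label{sec:form}

The right side of \eqref{eq:weld} is annihilated by $\partial_t+\frac i2\partial_s$. Hence, for any chain,
\begin{equation}\label{eq:V}
V/\zeta=\tfrac12\theta_s-i\theta_t\quad\text{at }\zeta=e^{i\theta(s,t)}.
\end{equation}
So $V/\zeta$ is the holomorphic function that has real part $m/2$ on $\partial\D$ and is real at $0$. For any smooth holomorphic family $z$, the string \eqref{eq:X} satisfies
\begin{equation}\label{eq:kin}
X_s=i\zeta mf,\qquad X_t+\tfrac i2X_s=z_t-Vf=\Phi .
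\end{equation}

\begin{remark}
By \eqref{eq:V}, $\theta$ solves the tangential Peskin problem of \cite{Tong}, with time rescaled by a factor $2$. In \cite{TW} that equation governs circular strings. Here it governs the conformal parameter of every string.
\end{remark}

\subsection{Proof of Proposition \ref{prop:form}}

\emph{The chain.} Since $\theta_0$ is a smooth diffeomorphism, the classical welding theorem (see \cite{Kir}) gives conformal maps $\varphi_0$ and $\gamma$ onto the two sides of a smooth Jordan curve, with $\varphi_0(e^{i\theta_0(s)})=\gamma(e^{is})$. We normalize them by a M\"obius map. Riemann maps depend smoothly on a smooth boundary, so $\gamma$ is a chain with the stated regularity.

If $\tilde\gamma$ is another chain, then $\tilde\varphi_0\circ\varphi_0^{-1}$ and $\tilde\gamma\circ\gamma^{-1}$ are $H^1$ up to the curve and have equal traces on it. Together they form an entire function of linear growth. By the normalization it is a positive multiple of the identity.

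\emph{The Stokes system.} We use the classical Goursat representation in the following form, with $z$ as the variable in $\Omega_t$. Incompressibility means $\Re u_z=0$. The traction on a line element $dz$ is then $ip\,dz+2iu_{\bar z}\,d\bar z$, and the momentum equation says that this form is closed. So it equals $2i\,dW$, where
\[
W_z=p/2,\qquad W_{\bar z}=u_{\bar z}.
\]
Thus $\Phi=u-W$ is holomorphic and $W_z=-\Re\Phi_z$. Conversely, any such pair $(\Phi,W)$ gives a Stokes flow $u=\Phi+W$, $p=-2\Re\Phi_z$. After a constant is added to $W$, the force balance reads $W(X)=-\frac i2X_s$. The kinematic condition then becomes
\begin{equation}\label{eq:CR}
X_t+\tfrac i2X_s=\Phi(X,t).
\end{equation}
Together with \eqref{eq:kin}, this shows that \eqref{eq:X} and \eqref{eq:W} give a solution.

\emph{Every solution has the form \eqref{eq:X}.} By \eqref{eq:CR}, the velocity of the holomorphic field $\Phi$ relative to the boundary is $\frac i2X_s$, which points inward. Its flow therefore defines smooth maps $\Psi_{\tau,t}:\overline{\Omega_\tau}\to\overline{\Omega_t}$ for $\tau\le t$, holomorphic in the interior. Define $Z(\cdot,t)$ on $\overline{\Sigma_t}$ by
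\[
Z=\Psi_{0,t}\circ z_0\circ\varphi_0^{-1}\ \text{ on }\overline{\Sigma_0},\qquad Z(\gamma(e^{is+\tau/2}),t)=\Psi_{\tau,t}(X(s,\tau))\ \text{ for }0\le\tau\le t .
\]
Since $\partial_\tau\Psi_{\tau,t}=-\Psi_{\tau,t}'\Phi$, equation \eqref{eq:CR} shows that $\partial_\tau+\frac i2\partial_s$ annihilates the last expression. So $Z$ is holomorphic on both sides of $\partial\Sigma_0$. It is continuous across this curve, hence holomorphic in $\Sigma_t$. Its boundary values are $X(\cdot,t)$, so it is conformal onto $\Omega_t$. Finally $Z_t=\Phi(Z,t)$. Therefore $z=Z\circ\varphi_t$ satisfies \eqref{eq:X} and $z_t-Vf=\Phi\circ z$, and \eqref{eq:W} follows. \qed

\subsection{The flow field, the moments and the energy}

From now on $u$, $\Phi$ and $W$ are functions of $\zeta$, and we write
\[
q=\Phi_\zeta,\qquad k=\Re(q/f),\qquad b=\tfrac12\zeta mf .
\]
Then \eqref{eq:W} says that $W_\zeta=-kf$ in $\D$ and $W=b$ on $\partial\D$. Also
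\begin{equation}\label{eq:ft}
f_t=q+(Vf)_\zeta,\qquad \partial_t|f|^2=2k|f|^2+\operatorname{div}(V|f|^2).
\end{equation}

Any $W\in H^1(\D)+\cH^2$ is the sum of the Cauchy integral of its boundary values and the area Cauchy transform of $W_{\bar\zeta}$. Hence $W(r\,\cdot)$ converges in $L^2(\partial\D)$ as $r\to1$, and for $\frac12\le r<1$,
\begin{equation}\label{eq:CP}
\begin{aligned}
\|W\|_{H^1(\D_r)}&\le C_r\big(\|W\|_{L^1(\partial\D)}+\|W_{\bar\zeta}\|_{L^2(\D)}\big),\\
\|W(r\,\cdot)\|_{L^2(\partial\D)}&\le C\big(\|W\|_{L^2(\partial\D)}+\|W_{\bar\zeta}\|_{L^2(\D)}\big).
\end{aligned}
\end{equation}
If $W\in H^1(\D)$ has boundary Fourier coefficients $w_j$, Stokes' theorem gives
\begin{equation}\label{eq:fourier}
\int_\D W_\zeta\bar\zeta^{j-1}dA=\pi w_j\quad(j\ge1),\qquad \int_\D\big(|W_\zeta|^2-|W_{\bar\zeta}|^2\big)dA=\pi\sum_{j\in\mathbb Z}j|w_j|^2 .
\end{equation}
The coefficients with $j\le0$ can be changed freely by adding an antiholomorphic function to $W$. So for smooth nonvanishing $f$, \eqref{eq:W} is solvable if and only if
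\begin{equation}\label{eq:star}
\int_\D kf\bar Q\,dA+\frac14\oint mf\bar Q=0
\end{equation}
for all holomorphic $Q$ that are smooth on $\overline\D$.

For any smooth holomorphic family, \eqref{eq:kin} gives $X_s=2ib$ and $X_{st}=-\frac i2X_{ss}+i\zeta mq$. If $b_j$ are the Fourier coefficients of $b$, it follows that
\begin{equation}\label{eq:dE}
\frac{dE}{dt}=4\pi\sum_{j\in\mathbb Z}j|b_j|^2+\Re\oint m\bar fq .
\end{equation}
For a classical solution, \eqref{eq:star} with $Q=q$ and \eqref{eq:fourier} turn this into $dE/dt=-\cD$. So a classical solution is a weak solution on $[0,T)$, and the next two lemmas apply to it.

\begin{lemma}\label{lem:flow}
Let $z$ be a weak solution, $u=\Phi+W$ and $p=-2k$.
\begin{enumerate}
\item For almost every $t$, $(u,p)$ solves the Stokes equations in the local coordinate $z$ wherever $f\ne0$. For every smooth divergence-free field $v$ on $\C$,
\begin{equation}\label{eq:momentum}
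4\Re\int_\D u_{\bar\zeta}\,\overline{(v\circ z)_{\bar\zeta}}\,dA=-\int_\T X_s\cdot\partial_s\big(v(X)\big)\,ds .
\end{equation}
\item $u(re^{i\theta(s,t)},t)\to X_t$ in distributions on $\T\times(0,\infty)$ as $r\to1$.
\item $X(\cdot,t)\to X_0$ in $H^1(\T)$ as $t\to0$.
\end{enumerate}
\end{lemma}

The left side of \eqref{eq:momentum} is the integral of $(\nabla u+\nabla u^T):\nabla v$ over the sheet. So \eqref{eq:momentum} is the usual weak form of the force balance.

\begin{proof}
The local statement in (1) is the Goursat representation. Put $U=v\circ z$. Then
\[
\Re\int_{\D_r}\big(W_\zeta\overline{U_\zeta}-W_{\bar\zeta}\overline{U_{\bar\zeta}}\big)dA=\frac12\Im\int_{\partial\D_r}\overline W\,dU .
\]
The function $W_\zeta\overline{U_\zeta}=-k|f|^2\,\overline{v_z\circ z}$ is purely imaginary. Letting $r\to1$ and using $W=-\frac i2X_s$ on $\partial\D$, we obtain \eqref{eq:momentum}.

For (2), let $X^r=z(r\zeta,t)$ with $\zeta=e^{i\theta(s,t)}$. By \eqref{eq:V},
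\[
X^r_t+\tfrac i2X^r_s=\Phi(r\zeta)+\big(V(r\zeta)-rV(\zeta)\big)f(r\zeta).
\]
So $\Phi(r\zeta)\to X_t+\frac i2X_s$ in distributions. By \eqref{eq:CP}, $W(r\zeta)\to-\frac i2X_s$ in $L^2_{loc}$.

For (3), the strings $X(\cdot,t)$ are bounded in $H^1$ for small $t$, because $z(0,t)$ lies in their convex hull. Let $Y$ be a uniform limit along a sequence $t\to0$. Since $\theta(\cdot,t)\to\theta_0$, the boundary values of $z(\cdot,t)$ converge uniformly to $Y\circ\theta_0^{-1}$. In the interior $z(\cdot,t)\to z_0$, so $Y=X_0$. The energy inequality makes the convergence strong in $H^1$.
\end{proof}

\begin{lemma}\label{lem:moments}
For a weak solution, every $t>0$, and every holomorphic $g\in C(\overline\D)$,
\begin{equation}\label{eq:mom}
\int_\D g\,|f(\cdot,t)|^2dA=\int_\D g\,d\nu_t .
\end{equation}
\end{lemma}

\begin{proof}
Let $G(\zeta,\tau)$ be smooth on $\overline\D\times(0,t]$ and holomorphic in $\zeta$. By \eqref{eq:ft},
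\begin{equation}\label{eq:dmom}
\frac d{d\tau}\int_{\D_r}G|f|^2dA=\int_{\D_r}(G_\tau-VG_\zeta+2kG)|f|^2dA+r^2\int_{|\zeta|=r}G|f|^2\Re(V/\zeta)\,d\theta .
\end{equation}
Since $kf=-W_\zeta$, we have $2\int_{\D_r}kG|f|^2dA=-\int_{|\zeta|=r}\zeta\overline WfG\,d\theta$. As $r\to1$ this tends to $-\frac12\oint Gm|f|^2$ and cancels the last term of \eqref{eq:dmom}. By \eqref{eq:CP} the convergence is dominated, locally in time.

It suffices to treat a polynomial $g$. The function $G=g\circ\varphi_t^{-1}\circ\varphi_\tau$ satisfies $G_\tau=VG_\zeta$, so $\int_\D G|f|^2dA$ is independent of $\tau\in(0,t]$. As $\tau\to0$, $G\to g\circ\omega_t$ boundedly and $f\to z_0'$ locally uniformly. Moreover $\int_\D|f|^2dA=\frac12\int_\T\Im(\bar XX_s)\,ds\to\pi R^2$ by Lemma \ref{lem:flow}. Hence $f\to z_0'$ in $L^2(\D)$, and \eqref{eq:mom} follows.
\end{proof}

\section{A Priori Estimates}\label{sec:est}

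\subsection{Estimates for the chain}

\begin{lemma}\label{lem:chain}
For every chain, $\sup_\D|\omega_t|$ is nonincreasing in $t$ and is at most $4e^{-t/2}$. For $t\ge1$, $\|\theta_s(\cdot,t)-1\|_{C^j}\le C_je^{-t/2}$, with $C_j$ depending only on $j$.
\end{lemma}

\begin{proof}
Monotonicity follows from Schwarz's lemma. The function $\chi(\xi)=\varphi_t^{-1}(\gamma(e^{t/2}\xi))$ maps the annulus $e^{-t/2}<|\xi|<1$ conformally onto $\D\setminus K$, where $K$ is a continuum containing $\omega_t(\D)$, and in particular $0$. Gr\"otzsch's modulus theorem \cite{LV} gives $t/2\le\ln(4/\max_K|\zeta|)$, which is the first bound.

The harmonic function $\ln|\chi/\xi|$ vanishes on $|\xi|=1$, and by the first bound it is at most $\ln4$. Its mean on each circle is zero, because $\ln(\chi/\xi)$ is single-valued. So its Fourier coefficients on each circle are at most $2\ln4$ in modulus. Writing it as $\sum_{l\neq0}c_l(r^{-|l|}-r^{|l|})e^{ils}$, we obtain $|c_l|\le Ce^{-|l|t/2}$ for $t\ge1$. The Cauchy--Riemann equations give $\theta_s-1=-2\sum|l|c_le^{ils}$.
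\end{proof}

\subsection{The moment problem}

In this subsection $\nu$ is a positive measure of mass $\pi R^2$ supported in $\overline{\D_\rho}$, where $0<\rho<1$. We say that a holomorphic $f\in L^2(\D)$ \emph{has the moments of $\nu$} if \eqref{eq:mom} holds with $\nu$ in place of $\nu_t$. We define $\cJ$ by \eqref{eq:J} in the same way. The first lemma is the standard Schwarz function argument for quadrature domains \cite{AS}.

\begin{lemma}\label{lem:reflect}
Let $z$ be holomorphic in $\D$, and continuous and injective on $\overline\D$. If $f=z_\zeta$ has the moments of $\nu$, then $z$ extends holomorphically to $\D_{1/\rho}$. For $\rho<r<1$,
\[
\sup_{|\zeta|\le1/r}|z(\zeta)-z(0)|\le C(\rho,r)\,R^2/|f(0)| .
\]
\end{lemma}

\begin{proof}
Assume $z(0)=0$ and let $\Omega=z(\D)$. Define
\[
K(a)=\frac1\pi\int_\Omega\frac{dA(w)}{a-w}-\frac1\pi\int_\D\frac{d\nu(\zeta)}{a-z(\zeta)} .
\]
This function is continuous outside $z(\overline{\D_\rho})$. By the moment condition it vanishes outside $\overline\Omega$, and hence on $\partial\Omega$. So $\bar z-K\circ z$ is holomorphic in $\rho<|\zeta|<1$ and has continuous boundary values $\bar z$ on $\partial\D$. Reflection extends $z$ through $\overline{z(1/\bar\zeta)}=\overline{z(\zeta)}-K(z(\zeta))$.

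On $|\zeta|=r$, Koebe's distortion theorem gives $|z|\le C|f(0)|\le CR$ and $\operatorname{dist}(z(\zeta),z(\overline{\D_\rho}))\ge c|f(0)|$. The integral over $\Omega$ is at most $CR$. The estimate follows from the maximum principle.
\end{proof}

\begin{lemma}\label{lem:min}
Let $f$ be holomorphic near $\overline\D$, zero-free in $\D$, and have the moments of $\nu$. Then $f$ minimizes $\cJ$, and every minimizer is a unimodular multiple of $f$.
\end{lemma}

\begin{proof}
Since $f$ is bounded, dilation shows that $\int\psi|f|^2dA=\int\psi\,d\nu$ for every harmonic $\psi\in L^1(\D)$. Let $\tilde f$ be a competitor and take $\psi_r=\ln|\tilde f(r\zeta)/f(\zeta)|$. Then
\[
\cJ(\tilde f(r\,\cdot))-\cJ(f)=\int_\D(e^{2\psi_r}-1-2\psi_r)|f|^2dA .
\]
The integrand is nonnegative. By Fatou's lemma $\cJ(\tilde f)\ge\cJ(f)$, and equality forces $|\tilde f|=|f|$.
\end{proof}

\begin{lemma}\label{lem:small}
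If $\rho\le1/8$, there is a function $f=f_0(1+\sum_{j\ge1}g_j\zeta^j)$ that has the moments of $\nu$ and satisfies $\sum_j(8\rho)^{-j}|g_j|\le\frac12$ and $|f_0-R|\le CR\rho^2$.
\end{lemma}

\begin{proof}
Put $\mu_j=(\pi R^2)^{-1}\int\bar\zeta^jd\nu$, so that $|\mu_j|\le\rho^j$, and put $S(g)=1+\sum_l|g_l|^2/(l+1)$. With $f_0=R\,S(g)^{-1/2}$, the moment conditions become
\[
g_j=(j+1)\mu_jS(g)-\sum_{l\ge1}\frac{j+1}{j+l+1}\,g_{j+l}\,\bar g_l,\qquad j\ge1 .
\]
Use the norm $\|g\|=\sum_j(8\rho)^{-j}|g_j|$. Since $\sum_{j\geq1}(j+1)8^{-j}=15/49<1/3$, the right side has norm at most $\frac13(1+\frac12\|g\|^2)+\frac12\|g\|^2$. So it maps the ball $\|g\|\le\frac12$ to itself. Its Lipschitz constant there is at most $\frac16+\frac12$, and it has a fixed point.
\end{proof}

\section{Classical Solutions}\label{sec:classical}

Let $B$ be the orthogonal projection of $L^2(\D;\R)$ onto the harmonic functions. Its kernel is $\Delta H_0^2(\D)$, and it is bounded on each $H^j(\D)$. Let $\varrho$ be smooth and positive on $\overline\D$. For harmonic $\psi$ and $g$, the equation $B(\varrho\psi)=g$ means that $\psi=(g+\Delta U)/\varrho$, where $U\in H^2_0$ solves $\Delta(\varrho^{-1}\Delta U)=-\Delta(g/\varrho)$. The Lax--Milgram lemma and elliptic regularity therefore show that
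\begin{equation}\label{eq:iso}
\psi\mapsto B(\varrho\psi)\ \text{ is an isomorphism of the harmonic functions in }H^j(\D),\quad j\ge0 .
\end{equation}

\subsection{Existence and uniqueness}

\begin{proof}[Proof of Theorem \ref{thm:formula}]
By Proposition \ref{prop:form} and Lemmas \ref{lem:moments}, \ref{lem:reflect} and \ref{lem:min}, every classical solution is given by the stated formula. This proves uniqueness.

For existence, let $M_j(t)=\int\zeta^jd\nu_t=\frac1{2i}\int_{\partial\D}\omega_t^j\,\bar z_0\,dz_0$. The map $\omega_t$ is smooth on $\overline\D\times[0,\infty)$, with $|\omega_t|\le1$ and $\omega_t'\ne0$. Repeated integration by parts shows that $M_j$ and its time derivatives decay faster than any power of $j$, locally uniformly in $t\geq0$. For $h=\ln|f|$, condition \eqref{eq:mom} reads
\begin{equation}\label{eq:IFT}
B(e^{2h})=\frac1\pi\Big(M_0+2\Re\sum_{j\ge1}(j+1)\overline{M_j(t)}\,\zeta^j\Big),
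\end{equation}
and the right side is smooth on $\overline\D\times[0,\infty)$.

At $t=0$, $h=\ln|z_0'|$ is a solution. By \eqref{eq:iso} and the implicit function theorem, \eqref{eq:IFT} has a harmonic solution $h(t)\in H^2(\D)$ for small $t$. It determines $z(\cdot,t)$ once we keep $z(0,t)$ and $\arg f(0,t)$ fixed. This map is close to $z_0$ in $C^1(\overline\D)$, hence injective. By Lemma \ref{lem:reflect} it is smooth on $\overline\D$. We can therefore apply the implicit function theorem in every $H^j$ at each of these times, and $z$ is smooth in $(\zeta,t)$.

Since $\partial_t\omega_t=-V\circ\omega_t$, differentiating \eqref{eq:mom} gives $\frac d{dt}\int g|f|^2dA=-\int Vg'|f|^2dA$. Identity \eqref{eq:dmom} with $r=1$ holds for any smooth family. Comparing the two, we obtain \eqref{eq:star} with $Q=fg$, and hence for every $Q$. By Proposition \ref{prop:form}, \eqref{eq:X} is a classical solution. Uniqueness then yields a maximal one.
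\end{proof}

\subsection{Singularities and exponential convergence}

\begin{proof}[Proof of Theorem \ref{thm:dichotomy}]
Apply rigid motions so that $z(0,t)=0<f(0,t)$. Suppose $T<\infty$. On $[0,T]$ we have $m\ge c$, so the energy bounds $f$ in $\cH^2$. The functions $f(\cdot,t)$ are thus precompact in $L^2(\D)$. Their limit points have norm $\sqrt\pi R$, so they are zero-free by Hurwitz's theorem. In particular $f(0,t)\ge c$.

By Lemmas \ref{lem:chain} and \ref{lem:reflect}, the maps $z(\cdot,t)$ with $T/2\le t<T$ are uniformly bounded on a disc of radius greater than $1$. Every limit point of $f$ as $t\to T$ has the moments of $\nu_T$. By Lemma \ref{lem:min} there is only one. So $X(\cdot,t)$ converges in $C^\infty$ to a real-analytic string $X(\cdot,T)$.

If this string were well-stretched, we could solve \eqref{eq:IFT} near $t=T$ and continue the solution. Hence it has a double point, or $f(\cdot,T)$ vanishes somewhere on $\partial\D$. Such a zero is simple because $z(\cdot,T)$ is injective in $\D$, and so it produces a cusp.

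For $t\ge7$ we have $\rho=4e^{-t/2}\le4e^{-7/2}<1/8$. By Lemmas \ref{lem:chain} and \ref{lem:min}, the minimizer of $\cJ_t$ is the function from Lemma \ref{lem:small}. It has positive real part on $\overline\D$, so its primitive is injective there and defines a well-stretched string. Consequently $T<\infty$ implies $T<7$. If $T=\infty$, Lemma \ref{lem:small} gives $\|z(\cdot,t)-R\zeta\|_{C^j(\overline\D)}\le C_jRe^{-t/2}$ for $t\ge7$. Together with the estimate for $\theta_s$ in Lemma \ref{lem:chain}, this proves (1). The examples are given in Appendix \ref{app}.
\end{proof}

\section{Existence of Global Weak Solutions}\label{sec:weak}

Because $m$ is known in advance, the boundary condition in \eqref{eq:W} is linear in $f$. The nonlinearity sits in the interior, where bounded families of holomorphic functions are compact. This is why no defect will appear.

\subsection{Chains for finite-energy data}

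\begin{lemma}\label{lem:approx}
Let $X_0$ be as in Theorem \ref{thm:weak}. There are $r_n\uparrow1$ and smooth diffeomorphisms $\theta_0^n$ such that $X_0^n=z_0(r_ne^{i\theta_0^n})\to X_0$ in $H^1$. The functions $\theta^n,m^n,V^n$ of their chains converge smoothly, locally in $t>0$, to those of a chain for $X_0$. Moreover
\begin{equation}\label{eq:msmall}
\lim_{t\to0}\sup_n\int_0^t\oint m^n\,d\tau=0 .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: the data.} Take any $r_n\uparrow1$. Let $\ell_n(\theta)$ and $\ell(\theta)$ be the arclength functions of $z_0(r_ne^{i\theta})$ and $z_0(e^{i\theta})$. Since $z_0'\in\cH^1$, we have $\ell_n'\to\ell'$ in $L^1$ and $\ell'>0$ almost everywhere. The function $\lambda=\ell\circ\theta_0$ has derivative $|X_0'|\in L^2$. Choose smooth $\lambda_n\to\lambda$ in $H^1_{loc}$, with $\lambda_n'$ positive and periodic and with the same increment over a period as $\ell_n$. Set $\theta_0^n=\ell_n^{-1}\circ\lambda_n$.

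Then $\theta_0^n\to\theta_0$ uniformly and the energies converge, so $X_0^n\to X_0$ in $H^1$. If a set $S$ has small measure, so does $\lambda_n(S)$, and hence so does $\theta_0^n(S)$, uniformly in $n$. In other words, the derivatives $(\theta_0^n)'$ are equi-integrable.

\emph{Step 2: small times.} We omit the index $n$. Let $a(t)=-\ln\omega_t'(0)$. By \eqref{eq:V}, $4\pi a(t)=\int_0^t\oint m\,d\tau$. Define
\[
\beta=\Im\ln(\omega_t/\zeta)\ \text{ on }\D,\qquad \Theta(s,y)=\arg\varphi_t^{-1}(\gamma(e^{is+y}))\ \text{ on }\mathcal C=\T\times[0,t/2],
\]
with $\beta(0)=0$. Then $\Theta-s$ is periodic, $\Theta(s,t/2)=\theta(s,t)$, and
\begin{equation}\label{eq:match}
\Theta(s,0)=\theta_0(s)+\beta(e^{i\theta_0(s)}).
\end{equation}
Compute the area of the image of $\Sigma_t\setminus\varphi_0(\D_\epsilon)$ under $\ln\varphi_t^{-1}$, and let $\epsilon\to0$. This gives
\begin{equation}\label{eq:dirichlet}
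\int_\D|\nabla\beta|^2+\int_{\mathcal C}|\nabla\Theta|^2=2\pi a(t).
\end{equation}
The pair $(\beta,\Theta)$ minimizes the left side subject to \eqref{eq:match}. Indeed, an admissible variation is a function $\chi$ on $\Sigma_t$. The first variation is twice
\[
\int_{\Sigma_t}\nabla\arg\varphi_t^{-1}\cdot\nabla\chi-\int_\D\nabla\arg\zeta\cdot\nabla(\chi\circ\varphi_0),
\]
and both terms vanish by conformal invariance and integration in the angle.

Choose $\vartheta(s)$ with $\vartheta'=c_K\min(\theta_0',K)$, where $c_K$ makes its increment over a period equal to $2\pi$. As a competitor use $\vartheta$ on $\mathcal C$ and the harmonic extension of $\vartheta\circ\theta_0^{-1}-\mathrm{id}$ on $\D$. We obtain
\[
2\pi a(t)\le\pi c_K^2K^2t+\|(\vartheta\circ\theta_0^{-1})'-1\|_{L^2}^2 .
\]
The derivative $(\vartheta\circ\theta_0^{-1})'$ lies in $[0,c_K]$, and equals $c_K$ outside a set of measure $\int_{\{\theta_0'>K\}}\theta_0'\,ds$. By equi-integrability, $c_K\to1$ and the last term tends to $0$ as $K\to\infty$, uniformly in $n$. This proves \eqref{eq:msmall}.

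By \eqref{eq:match} and \eqref{eq:dirichlet},
\[
\oint\beta^2\le2\pi a,\qquad \int_\T|\theta(\cdot,t)-\theta_0-\beta(e^{i\theta_0})|^2ds\le\pi ta .
\]
Equi-integrability now shows that $\theta(\theta_0^{-1}(\cdot),t)$ tends to the identity in measure. These functions are increasing. Hence $\theta^n(\cdot,t)\to\theta_0^n$ as $t\to0$, uniformly in $s$ and $n$.

\emph{Step 3: the limit.} Normalize $|(\gamma^n)'(\infty)|=1$, so that $\Sigma_0^n\subset\D_4$. Along a subsequence, $\gamma^n\to\gamma$ and $\varphi_0^n\to\varphi_0$ locally uniformly. For $t>0$ the curves $\partial\Sigma^n_t$ converge smoothly, and so do $\varphi^n_t,\theta^n,m^n,V^n$. By Step 2, $\varphi_0$ is nonconstant, $\varphi_t\to\varphi_0$, and $\theta(\cdot,t)\to\theta_0$ uniformly.

The boundary values of $\varphi_0^n$ and $\gamma^n$ are bounded in $L^\infty\cap H^{1/2}$. By the welding identity for each $n$ and equi-integrability,
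\[
\lim_{r\to1}\sup_n\int_\T\big|\varphi_0^n(re^{i\theta_0^n(s)})-\gamma^n(r^{-1}e^{is})\big|\,d\theta_0^n(s)=0 .
\]
Letting $n\to\infty$ and then $r\to1$ gives the welding identity of Definition \ref{def:chain}.
\end{proof}

\subsection{Approximate solutions}

We fix the rotation of the sheet by the condition
\begin{equation}\label{eq:gauge}
\Im\int_{\D_{1/2}}q\bar f\,dA=0 .
\end{equation}

\begin{lemma}\label{lem:galerkin}
Let $X_0$ be smooth and well-stretched, and let $n\ge2$. On $[0,n]$ there are polynomials $f\not\equiv0$ and $q$ in $\zeta$, and $W\in H^1(\D)$, such that \eqref{eq:gauge} holds, $W_\zeta=-kf$, and each of the following quantities is at most $1/n$:
\begin{gather*}
\|f(\cdot,0)-z_0'\|_{L^\infty},\qquad \sup_{|\zeta|\le1-1/n,\ t\le n}|f_t-q-(Vf)_\zeta|,\qquad \|W-b\|_{L^2(\partial\D\times(0,n))},\\
\sup_{t\le n}\Big(E(t)+\int_0^t\cD\,d\tau\Big)-\frac12\int_\T|X_0'|^2ds,\qquad \sup_{t\le n}\Big|\int_\D|f|^2dA-\pi R^2\Big| .
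\end{gather*}
\end{lemma}

\begin{proof}
Constants here may depend on $X_0$ and $n$. Let $P_N$ truncate Taylor series to the space $\mathcal P_N$ of polynomials of degree at most $N$. For $f\in\mathcal P_N\setminus\{0\}$, the real bilinear form $\int_\D\Re(q/f)\Re(Q/f)|f|^2dA$ on $\mathcal P_N$ is nonnegative, with kernel $i\R f$. The functional $Q\mapsto\Re\oint mf\bar Q$ vanishes on this kernel. So exactly one $q\in\mathcal P_N$ satisfies \eqref{eq:gauge} together with \eqref{eq:star} for all $Q\in\mathcal P_N$. It is continuous in $(f,t)$ and homogeneous of degree one in $f$. Hence, for $\varepsilon>0$,
\[
f_t=q+P_N(Vf)_\zeta-\varepsilon(\zeta\partial_\zeta)^2f,\qquad f(\cdot,0)=P_Nz_0',
\]
has a solution on $[0,n]$ that never becomes the zero polynomial.

Let $W\in H^1(\D)$ solve $W_\zeta=-kf$ with $w_j=b_j$ for $j\le0$. By \eqref{eq:fourier} and \eqref{eq:star}, $w_j=b_j$ for all $j\le N+1$. Taking $Q=q$ in \eqref{eq:star}, we see that the right side of \eqref{eq:dE} equals
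\begin{equation}\label{eq:gal}
4\pi\sum_jj|b_j|^2-4\|kf\|_{L^2(\D)}^2=-\cD+4\pi\sum_{j>N+1}j(|b_j|^2-|w_j|^2)\le-\cD+\frac CN\|f\|_{H^1(\partial\D)}^2 .
\end{equation}
Two more terms enter $dE/dt$. The truncation contributes $\Re\oint m\bar f(P_N-1)(Vf)_\zeta$, which is at most $CN^{-1}\|f\|^2_{H^1(\partial\D)}$. The regularization contributes $-\varepsilon\oint m|f_\theta|^2+\frac\varepsilon2\oint m_{\theta\theta}|f|^2$. For $N\ge C/\varepsilon$ we conclude that
\[
\frac{dE}{dt}+\cD+c\varepsilon\oint|f_\theta|^2\le C\varepsilon E .
\]
By \eqref{eq:star} with $Q=f$,
\[
\frac d{dt}\int_\D|f|^2dA=-2\varepsilon\int_\D|\zeta f_\zeta|^2dA\ge-C\varepsilon\|f\|_{L^2(\partial\D)}\|f_\theta\|_{L^2(\partial\D)} .
\]
So the area changes by $O(\sqrt\varepsilon)$.

The energy balance, written with the left side of \eqref{eq:gal}, also bounds $\int_0^n\|kf\|_{L^2}^2dt$ by a constant $C_\varepsilon$ independent of $N$. Bessel's inequality and \eqref{eq:fourier} give $\pi\sum_{j\ge1}j|w_j|^2\le\|kf\|^2_{L^2}$. Therefore $\|W-b\|_{L^2(\partial\D\times(0,n))}^2\le C_\varepsilon/N$. Finally, $f$ is bounded in $\cH^2$, so the two extra terms in its equation are small on $\D_{1-1/n}$. It remains to take $\varepsilon$ small and then $N$ large.
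\end{proof}

\subsection{Passage to the limit}

We need an interior Korn inequality that tolerates zeros of $f$.

\begin{lemma}\label{lem:korn}
Let $\mathcal F$ be a set of holomorphic functions on $\D$ that is compact for locally uniform convergence and does not contain $0$. For $r<1$ there are $r'<1$ and $C$ such that $\sup_{\D_r}|q|\le C\|\Re(q/f)f\|_{L^2(\D_{r'})}$ for all $f\in\mathcal F$ and all holomorphic $q$ satisfying \eqref{eq:gauge}.
\end{lemma}

\begin{proof}
By compactness it suffices to consider $f$ near one element of $\mathcal F$. Choose a circle of radius greater than $\max(r,\frac12)$ on which that element has no zeros. In a thin annulus around it, $q/f$ is holomorphic and its real part is controlled in $L^2$. So for some real $c$, the function $q/f-ic$ is controlled on the circle. The maximum principle controls $q-icf$ inside the circle, and \eqref{eq:gauge} then controls $c$.
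\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weak}]
Apply Lemma \ref{lem:galerkin} to the data $X_0^n$ of Lemma \ref{lem:approx}, with conformal maps $z_0(r_n\,\cdot)$, and call the result $(f^n,q^n,W^n)$. Since $\oint1/m^n=2\pi$, the energy bound gives
\[
\oint|f^n|\le C,\qquad \Big(\oint m^n|f^n|\Big)^2\le C\oint m^n .
\]
By \eqref{eq:CP} and \eqref{eq:msmall}, $W^n$ is bounded in $L^2(0,t_1;H^1(\D_r))$ for all $t_1<\infty$ and $r<1$. As long as $f^n$ lies in a fixed set $\mathcal F$ as in Lemma \ref{lem:korn}, we have for large $n$
\begin{equation}\label{eq:equi}
\sup_{\D_r}|f^n_t|\le C\Big(\|W^n\|_{H^1(\D_{r'})}+\oint m^n\Big)+\frac1n .
\end{equation}
The integral of the right side over a short time interval is small, uniformly in $n$.

First take $\mathcal F=\{\|f\|_{\cH^1}\le C,\ |f(0)|\ge\frac12|z_0'(0)|\}$. By \eqref{eq:equi}, $f^n$ stays in this set on an interval $[0,\tau]$ independent of $n$. On $[\tau,t_1]$ we have $m^n\ge c$, and we may take $\mathcal F=\{\|f\|_{\cH^2}\le C,\ \|f\|_{L^2(\D)}\ge R\}$. So \eqref{eq:equi} holds on all of $[0,t_1]$.

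Along a subsequence, $f^n\to f$ locally uniformly on $\D\times[0,\infty)$, with $f(\cdot,t)\not\equiv0$ and $f(\cdot,0)=z_0'$. We may also assume that, locally in time, $q^n\rightharpoonup q$ in $L^2_tL^2_{loc}$, $W^n\rightharpoonup W$ in $L^2_tH^1_{loc}$, and $W^n_{\bar\zeta}\rightharpoonup W_{\bar\zeta}$ in $L^2_tL^2(\D)$. Then $f_t=q+(Vf)_\zeta$ for $t>0$. The equation $\overline{f^n}W^n_\zeta=-\Re(\overline{f^n}q^n)$ passes to the limit, because each product has a locally uniformly convergent factor.

The boundary values of $W^n$ converge weakly in $L^2$, locally in $t>0$, to $\frac12\zeta mf$. The Cauchy representation used for \eqref{eq:CP} is weakly continuous. It shows that $W\in H^1(\D)+\cH^2$ and that $W$ has these boundary values. The energy inequality follows by lower semicontinuity. Hence $z=z_0(0)+\int_0^\zeta f$ is a weak solution.
\end{proof}

\section{Regularity, Uniqueness and Convergence of Weak Solutions}\label{sec:prop}

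We now prove Theorem \ref{thm:prop}. If $X(\cdot,t)$ is injective, then $z(\cdot,t)$ is injective on $\overline\D$ by the argument principle. Part (1) then follows from Lemmas \ref{lem:moments}, \ref{lem:reflect} and \ref{lem:min}.

\subsection{Weak--strong uniqueness}

Let $z_*$ be the classical solution, and mark its quantities by a star. Fix $t_1<T$; all constants below are uniform on $[0,t_1]$. By Proposition \ref{prop:form} the two solutions have the same $\theta$, $m$ and $\nu_t$. At each time apply a rigid motion to $z$ so that $z(0)=z_*(0)$ and $\int_\D f\bar f_*\,dA\ge0$. Put $\delta=f-f_*$ and $y=\oint|\delta|^2$.

The main observation is that equal moments make linear expressions in $\delta$ quadratically small. Let $L(Q)=\Re\sum_jQ_j\bar a_j$, where $Q_j$ are the Taylor coefficients of $Q$ and $a_j$ decays faster than any power of $j$. We claim that
\begin{equation}\label{eq:quad}
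|L(\delta)|\le C_L\|\delta\|_{L^2(\D)}^2 .
\end{equation}
The functional $\Im\int_\D Q\bar f_*\,dA$ is of the same type and vanishes at $\delta$. Subtracting a multiple of it, we may assume $L(if_*)=0$. Then $L(f_*g)=\int_\D\psi_1\Re g\,dA$ for all $g\in\cH^2$, with $\psi_1$ harmonic and smooth on $\overline\D$. By \eqref{eq:iso} there is a smooth harmonic $\psi$ with $B(|f_*|^2\psi)=\psi_1$. Lemma \ref{lem:moments} gives $\int_\D\psi(|f|^2-|f_*|^2)\,dA=0$. Taking $g=\delta/f_*$, we find
\[
L(\delta)=\int_\D\psi\Re(\delta\bar f_*)\,dA=-\frac12\int_\D\psi|\delta|^2dA,
\]
which proves \eqref{eq:quad}.

Applying \eqref{eq:quad} to the first $J$ Taylor coefficients gives $\|\delta\|_{L^2}^2\le C_J\|\delta\|^4_{L^2}+y/J$. Applying it to the linear part of the energy gives $E-E_*\ge\frac12\oint m|\delta|^2-C\|\delta\|^2_{L^2}$. We fix $J$ large and conclude that, for some $c,\eta>0$,
\begin{equation}\label{eq:coercive}
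E-E_*\ge cy\qquad\text{whenever }\|\delta\|_{L^2(\D)}\le\eta .
\end{equation}

Extend the classical velocity, through its stream function, to a smooth compactly supported divergence-free field $v$ on $\C$. By \eqref{eq:momentum} and $u_{\bar\zeta}=W_{\bar\zeta}$,
\[
\cD\ge\mathcal G(z):=-2\int_\T X_s\cdot\nabla v(X)X_s\,ds-4\int_\D|v_{\bar z}\circ z|^2|f|^2dA,
\]
and $\mathcal G(z_*)=\cD_*$. We have $\|z-z_*\|^2_{L^\infty}+\|X-X_*\|^2_{H^1}\le Cy$, and $y$ is bounded. Taylor expansion therefore gives $\mathcal G(z)=\cD_*+L(\delta)+O(y)$, with $L$ as in \eqref{eq:quad}. Thus $\cD\ge\cD_*-Cy$. The energy inequality for $z$ and the energy equality for $z_*$ yield
\[
E(t)-E_*(t)\le C\int_0^ty\,d\tau .
\]
The function $\|\delta\|_{L^2(\D)}$ is continuous in time and vanishes at $t=0$. By \eqref{eq:coercive} and Gr\"onwall's inequality, $y=0$ as long as $\|\delta\|_{L^2}\le\eta$. Hence $y=0$ on $[0,t_1]$, which proves part (2). \qed

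\subsection{Convergence to equilibrium}

By Lemma \ref{lem:chain}, $m\to1$ smoothly as $t\to\infty$. So for $t\ge1$, $f$ is bounded in $\cH^2$, and $\int_\D|f|^2dA=\pi R^2$. For $\chi\in C_c^\infty(\D)$, \eqref{eq:ft} and \eqref{eq:CP} give
\[
\Big|\frac d{dt}\int_\D\chi|f|^2dA\Big|\le C_\chi(1+\cD^{1/2}).
\]
Let $t_n\to\infty$. Since $\cD$ is integrable, there are $t_n'$ with $t_n'-t_n\to0$ at which \eqref{eq:W} holds and $\cD(t_n')\to0$. By the last estimate, $|f|^2$ has the same limit points along both sequences.

Suppose $f(\cdot,t_n')\rightharpoonup f_\infty$ in $\cH^2$. The Cauchy representation gives $W(\cdot,t_n')\to\frac12\zeta f_\infty$ in $H^1_{loc}$. Since $\bar fW_\zeta$ is real, the meromorphic function $(\zeta f_\infty)'/f_\infty$ is real and hence constant. So $f_\infty=c\zeta^{d-1}$ for an integer $d\ge1$. The area gives $|c|^2=dR^2$, and the energy gives $d\pi R^2\le E(0)$.

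The limit set of the continuous path $t\mapsto|f|^2$ is connected, so $d$ does not depend on the sequence. Weak convergence of $f$ in $\cH^2$ implies uniform convergence of $z-z(0)$. Together with Lemma \ref{lem:chain}, this proves part (3). \qed

\section{Conclusion and Discussion}\label{sec:conclusion}

When the exterior viscosity vanishes, the motion of a Hookean string splits into two parts. The conformal parameter of each material point is determined by welding a cylinder to the initial domain. The shape is then determined by its moments, through the convex problem \eqref{eq:J}. Theorems \ref{thm:formula} and \ref{thm:dichotomy} use both parts. The existence proof for Theorem \ref{thm:weak} uses only the first part, the energy and the area.

Both hypotheses enter through \eqref{eq:CR}. Hooke's law makes the coefficient of $X_s$ constant, and the absence of an exterior fluid leaves a single holomorphic function on the right. With two viscous fluids there is one such function for each side of the string, and the welding no longer decouples from the shape. For this reason our results say nothing about large data at equal viscosities.

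After a self-contact our weak solutions may overlap, since the model has no contact force. We impose no law on the motion of branch points. We do not know whether weak solutions are unique after the first singularity, or whether a limit with $d>1$ in Theorem \ref{thm:prop} can actually occur.

\appendix
\section{Solutions with Singularities}\label{app}

We construct the examples of Theorem \ref{thm:dichotomy} from cubic maps $z$, with $f=f_0+f_1\zeta+f_2\zeta^2$ and $|f_2|<f_0$.

\emph{A test for injectivity.} Following Dieudonn\'e, consider the divided difference of $z$ at the points $\eta e^{\pm i\alpha}$. It equals $f_0(1+a_1\eta+a_2\eta^2)$, where
\[
a_1=\frac{f_1}{f_0}\cos\alpha,\qquad a_2=\frac{f_2}{f_0}\,r,\qquad r=\frac{4\cos^2\alpha-1}3\in[-\tfrac13,1].
\]
Put $H(r)=(1-|a_2|^2)^2-|a_1-a_2\bar a_1|^2$, a polynomial in $r$. By the Schur--Cohn test, the quadratic in $\eta$ has no zero in $\D$ if and only if $H(r)\ge0$. It has a zero on $\partial\D$ if and only if $H(r)=0$. So the string is well-stretched when $H>0$ on $[-\frac13,1]$. A zero of $H$ at $r=1$ gives a zero of $f$ on $\partial\D$, and a zero at $r<1$ gives a double point.

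\emph{The evolution.} Write $V=v_0\zeta+v_1\zeta^2+\cdots$. By \eqref{eq:V}, $v_0>0$ and $x:=\bar v_1/(2v_0)=\oint\zeta m\big/\oint m$. At $t=0$ we can prescribe any $x\in\D$. Indeed, take $m$ to be the multiple of the Poisson kernel at $x$ for which $\oint1/m=2\pi$, and solve $\theta_0'=m(e^{i\theta_0})$.

If $z_0$ is cubic, the moments $\int\zeta^jd\nu_t$ vanish for $j\ge3$, because $\omega_t(0)=0$. The remaining three are local coordinates near any quadratic $f$ that has no zeros in $\D$ and at most simple zeros on $\partial\D$. To see this, suppose that a quadratic $Q$ with $Q(0)$ real satisfies $\int_\D\zeta^j\Re(Q\bar f)\,dA=0$ for $j\le2$. The same holds for $j\ge3$ automatically. Testing with the integrable harmonic function $\Re(Q/f)$ gives $Q\in i\R f$, so $Q=0$.

Near such an $f$, the moment conditions therefore define a smooth path of quadratics, depending smoothly on the initial one. With a dot denoting $v_0^{-1}\partial_t$, the identity $\frac d{dt}\int g\,d\nu_t=-\int Vg'\,d\nu_t$ becomes
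\begin{equation}\label{eq:ode}
\begin{gathered}
(6f_0^2+3|f_1|^2+2|f_2|^2)^{\displaystyle\cdot}=0,\qquad (f_0f_2)^{\displaystyle\cdot}=-2f_0f_2,\\
(3f_0f_1+2\bar f_1f_2)^{\displaystyle\cdot}=-(3f_0f_1+2\bar f_1f_2)-4xf_0f_2 .
\end{gathered}
\end{equation}

\emph{A cusp.} Take $(f_0,f_1,f_2)=(1,\frac{5+i}3,\frac{2+i}3)$, so that $f=(1+\zeta)(1+f_2\zeta)$. Then
\[
162H(r)=(1-r)\big[2(1-r)(5r-3)^2+27(1-r)^2+8r^2\big].
\]
So $H>0$ on $[-\frac13,1)$ and $H'(1)<0$. Define $x$ by $4xf_2=(-119+93i)/54$; then $|x|<1$. The solution of \eqref{eq:ode} at $t=0$ is
\[
(\dot f_0,\dot f_1,\dot f_2)=\Big(\frac32,\ -\frac{7+11i}9,\ -\frac72f_2\Big).
\]
The zero at $\zeta=-1$ has velocity $-(\dot f_0-\dot f_1+\dot f_2)/(1-f_2)=1/6$, so it enters $\D$. Hence $H(1)<0$ for small $t>0$.

\emph{A double point.} Take $(f_0,f_1,f_2)=(1,\sqrt3,\frac34)$ and $x=-9\sqrt3/16$. For real coefficients,
\[
H=(1-a_2)^2\big[(1+a_2)^2-a_1^2\big],
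\]
and here the bracket equals $(3r-2)^2/16$. The solution of \eqref{eq:ode} at $t=0$ is $(\dot f_0,\dot f_1,\dot f_2)=(1,-\frac7{8\sqrt3},-\frac94)$. At $r=\frac23$ the bracket has derivative $-\frac3{16}$. Hence $H(\frac23)<0$ for small $t>0$.

\emph{Conclusion.} In either case keep $\theta_0$, and take $z_0(\zeta)=z((1-\epsilon)\zeta)$ with $\epsilon>0$ small. This gives a real-analytic, well-stretched string with $H>0$. By continuous dependence, $\min H$ first vanishes at a small positive time. By Lemma \ref{lem:min} and the first part of Theorem \ref{thm:dichotomy}, the path of cubics is the classical solution, and this time is $T$.

The cubic at time $T$ is close to the one we started from. In the first example $H$ is then positive away from $r=1$ and decreasing near $r=1$, so it vanishes only at $r=1$. This is a cusp with no double point. In the second example $H(1)>0$, so there is a double point and no cusp. \qed

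\begin{thebibliography}{99}
\bibitem{ABKS} D. Aharonov, C. B\'en\'eteau, D. Khavinson and H. S. Shapiro, Extremal problems for nonvanishing functions in Bergman spaces, \emph{Oper. Theory Adv. Appl.} 158 (2005), 59--86.
\bibitem{AS} D. Aharonov and H. S. Shapiro, Domains on which analytic functions satisfy quadrature identities, \emph{J. Analyse Math.} 30 (1976), 39--73.
\bibitem{CS} S. Cameron and R. M. Strain, Critical local well-posedness for the fully nonlinear Peskin problem, arXiv:2112.00692.
\bibitem{CHN} K. Chen, R. Hu and Q.-H. Nguyen, Schauder-type estimates and well-posedness for nonlocal quasilinear evolution equations in fluid dynamics, arXiv:2604.10682.
\bibitem{CN} K. Chen and Q.-H. Nguyen, The Peskin problem with $\dot B^1_{\infty,\infty}$ initial data, arXiv:2107.13854.
\bibitem{CT} D. Crowdy and S. Tanveer, A theory of exact solutions for plane viscous blobs, \emph{J. Nonlinear Sci.} 8 (1998), 261--279.
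\bibitem{CHK} L. J. Cummings, S. D. Howison and J. R. King, Conserved quantities in Stokes flow with free surfaces, \emph{Phys. Fluids} 9 (1997), 477--480.
\bibitem{GH} E. Garc\'ia-Ju\'arez and S. V. Haziot, Critical well-posedness for the 2D Peskin problem with general tension, arXiv:2311.10157.
\bibitem{GHKMZ} E. Garc\'ia-Ju\'arez, S. V. Haziot, P.-C. Kuo, Y. Mori and H. Zhou, On the global asymptotic stability for the 3D Peskin problem at critical regularity, arXiv:2607.11731.
\bibitem{GMS} E. Garc\'ia-Ju\'arez, Y. Mori and R. M. Strain, The Peskin problem with viscosity contrast, \emph{Anal. PDE} 16 (2023), 785--838.
\bibitem{Ham} D. H. Hamilton, Generalized conformal welding, \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.} 16 (1991), 333--343.
\bibitem{Hop} R. W. Hopper, Plane Stokes flow driven by capillarity on a free surface, \emph{J. Fluid Mech.} 213 (1990), 349--375.
\bibitem{Kir} A. A. Kirillov, K\"ahler structures on $K$-orbits of the group of diffeomorphisms of a circle, \emph{Funct. Anal. Appl.} 21 (1987), 122--125.
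\bibitem{LV} O. Lehto and K. I. Virtanen, \emph{Quasiconformal Mappings in the Plane}, Springer, 1973.
\bibitem{LT} F.-H. Lin and J. Tong, Solvability of the Stokes immersed boundary problem in two dimensions, \emph{Comm. Pure Appl. Math.} 72 (2019), 159--226.
\bibitem{MRS} Y. Mori, A. Rodenberg and D. Spirn, Well-posedness and global behavior of the Peskin problem of an immersed elastic filament in Stokes flow, \emph{Comm. Pure Appl. Math.} 72 (2019), 887--980.
\bibitem{Pes} C. S. Peskin, The immersed boundary method, \emph{Acta Numer.} 11 (2002), 479--517.
\bibitem{Pom} Ch. Pommerenke, \emph{Boundary Behaviour of Conformal Maps}, Springer, 1992.
\bibitem{Ric} S. Richardson, Two-dimensional slow viscous flows with time-dependent free boundaries driven by surface tension, \emph{European J. Appl. Math.} 3 (1992), 193--207.
\bibitem{Sie} M. Siegel, Influence of surfactant on rounded and pointed bubbles in two-dimensional Stokes flow, \emph{SIAM J. Appl. Math.} 59 (1999), 1998--2027.
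\bibitem{Tong} J. Tong, Global solutions to the tangential Peskin problem in 2-D, arXiv:2205.14723.
\bibitem{TW} J. Tong and D. Wei, Geometric properties of the 2-D Peskin problem, arXiv:2304.09556.
\bibitem{TW2} J. Tong and D. Wei, The immersed boundary problem in 2-D: the Navier--Stokes case, arXiv:2511.16189.
\end{thebibliography}

\end{document}
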